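\documentclass[a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\newcommand\bE{{\mathbb E}}
\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\hor{{\mathsf h}}
\newcommand\Const{{C_\#}}
\newcommand\const{{c_\#}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\Div{\operatorname{div}}
\newcommand\Liou{\operatorname{Liou}}

\begin{document}
\title[Mather acceleration versus Bessel diffusions]{Mather acceleration versus Bessel diffusions on hyperbolic manifolds}
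\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle on a closed hyperbolic manifold of dimension $d$, driven by a smooth periodic (or more general) potential. We compare its energy with a one-dimensional diffusion, with an error that can be controlled for all times. It follows that, as soon as the force depends on time, the orbits whose energy tends to infinity have positive volume if and only if $d\geq 6$. In that case they fill all but a vanishing fraction of the high energy surfaces, and their energy grows with exponent $2/5$. For $d\leq 5$ almost every orbit keeps returning below a fixed energy.
\end{abstract}

\keywords{Mather acceleration, Arnold diffusion, averaging, fast-slow systems}
\subjclass[2020]{37J40, 37D30, 37A50, 70K65}
\maketitle

\section{Introduction}
Let $M$ be a closed connected Riemannian manifold of dimension $d\geq2$. We consider the equation
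\begin{equation}\label{eq:newton}
\nabla_t\dot q=-\nabla V(q,t),\qquad E=\tfrac12|\dot q|^2+V(q,t),
\end{equation}
where $V\in\cC^\infty(M\times\bR)$ is bounded together with each of its derivatives. Subtracting a function of $t$, we assume $\int_MV(q,t)\,dq=0$ for all $t$. An orbit is \emph{escaping} if $E(t)\to\infty$ as $t\to+\infty$.

Mather discovered that, for a generic metric on the two-torus and a generic periodic potential, \eqref{eq:newton} has orbits of unbounded energy. His result has become a standard model of Arnold diffusion. Proofs, and extensions to other manifolds and to quasi-periodic or recurrent forcing, are in \cite{BT,DLS1,DLS2,GT,GdL}, and one can even obtain energy growing linearly in time. These orbits shadow a carefully chosen chain of hyperbolic closed geodesics, and the constructions give no set of positive volume. This leaves a basic question, of the kind discussed in the survey \cite{Do08}:
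\begin{center}
\emph{can the escaping orbits of \eqref{eq:newton} have positive volume?}
\end{center}
As far as we know, no example has been published, on any closed manifold. We answer the question completely under the following assumptions.
\begin{enumerate}[label=\textup{(A\arabic*)},ref=(A\arabic*)]
\item\label{a:hyp} $M$ has constant curvature $-1$.
\item\label{a:force} There are $\tau,\eta>0$ such that each time interval of length $\tau$ contains a $t$ with $\sup_M|\nabla\partial_tV(\cdot,t)|\geq\eta$.
\end{enumerate}
Manifolds as in \ref{a:hyp} exist in every dimension. For a periodic or quasi-periodic potential, \ref{a:force} only says that the force depends on time. No smallness or genericity is required.

For a particle of large speed $v$ one expects the following regimes.
\begin{itemize}
\item{\bf Geodesic times:} for $t\ll v^{-1}\log v$ the particle follows a geodesic.
\item{\bf Adiabatic times:} afterwards, as long as $t\ll v^5$, position and direction equidistribute while the relative change of the energy stays small.
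\item{\bf Diffusive times:} for $t$ of order $v^5$ the fluctuations add up and the energy changes by a factor of order one.
\item{\bf Infinite times:} the energy crosses many diffusive scales, and either escapes or comes back.
\end{itemize}
Our question concerns the last regime. We reach it through a precise description of the third.

\subsection{Diffusive times}\ \newline
De Simoi, Liverani, Poquet and Volk \cite{DLPV}, building on \cite{DL}, compare the slow variable of a fast-slow partially hyperbolic map with a Freidlin--Wentzell diffusion whose variance is given by the Green--Kubo formula. They then read properties of the map from the diffusion. We apply this idea to \eqref{eq:newton}. The fast motion is the geodesic flow, the clock is the arclength $s$, and the slow variable is $y=\frac12\log 2E$. The diffusion has generator
\begin{equation}\label{eq:generator}
\cA F=\bar D\,e^{-6y}\big(F''+(d-5)F'\big),
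\end{equation}
where $\bar D>0$ is the Green--Kubo coefficient of $\partial_tV$, averaged in time. For periodic $V$ it is a constant, and $e^y$ is then a time-changed Bessel process of dimension $d-3$. Such a process is transient exactly when $d\geq6$.

Two features are absent from \cite{DLPV}. The averaged dynamics is neutral, so the drift in \eqref{eq:generator} is as small as the variance, and one has to compute the response of the fast motion to the forcing. Moreover, we need all times, and the small parameter $e^{-y}$ changes along the orbit. For these reasons we compare generators instead of coupling paths. Proposition \ref{prop:dynkin} shows that \eqref{eq:newton} obeys the Dynkin formula of $\cA$, with relative error $\cO(y^2e^{-y})$, on time intervals of any length.

\subsection{Infinite times}\ \newline
For $d\geq6$ we prove in Theorem \ref{thm:escape} that, on the surface of energy $E_0$, the proportion of non-escaping orbits is $\cO(E_0^{-a})$ for every $a<(d-5)/2$. Moreover, for almost every escaping orbit and every $\zeta>0$,
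\[
t^{2/5-\zeta}\leq E(t)\leq t^{2/5+\zeta}.
\]
The upper bound holds for all large $t$, and the lower bound outside a set of times of density zero.

For $d\leq5$ we prove in Theorem \ref{thm:return} that almost every orbit satisfies $\liminf E(t)\leq E_*$, where $E_*$ depends only on $M$ and $V$. Thus \emph{the escaping orbits have positive volume if and only if $d\geq6$}. In every dimension, the orbits with linearly growing energy form a null set.

\subsection{Related work}\ \newline
Energy diffusion in slowly driven chaotic systems was predicted in \cite{Ott,Ja}. The exponent $2/5$ and the role of dimension five are known for \emph{random} models: see \cite{ADLP} and the theorem of Soret and De Bi\`evre \cite{SD} on a Markov chain of collisions. Random force fields are treated in \cite{DK}. For the Galton board, Chernov and Dolgopyat \cite{CD} deduced recurrence from a diffusion approximation. A diffusion limit for the energy in the Mather problem is the subject of an unpublished manuscript by Dolgopyat and de la Llave, which we know only at second hand and do not use. Our statements concern individual orbits over infinite time, which such a limit does not decide by itself.

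Standard pairs, and their use in linear response, are due to Dolgopyat \cite{Do04,Do05}. The integration by parts along them is also central in \cite{GL}. Corrected test functions go back to \cite{PSV}, and the final Lyapunov function arguments are in the spirit of Lamperti \cite{La}. We use \ref{a:hyp} to have smooth stable and unstable bundles. Variable negative curvature is not covered.

\tableofcontents

\section{The geodesic flow: a recap}\label{sec:recap}
We write $\Const,\const$ for positive constants that depend only on $M$ and $V$. Unless stated otherwise, the same holds for the constants in $\cO(\cdot)$. We set $V_t=\partial_tV$ and $V_{tt}=\partial_t^2V$.

Passing to a double cover, we assume that $M$ is oriented. Let $n=d-1$. The bundle $\bF$ of oriented orthonormal frames $x=(q;e_0,\dots,e_n)$ is a compact quotient of $SO_0(d,1)$. Let $m$ be its Haar probability and $\av G=\int G\,dm$. The map $x\mapsto(q,e_0)$ sends $m$ to the normalised Liouville measure $\Liou$ on the unit tangent bundle $SM$. Functions on $M$ are regarded as functions on $\bF$.

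Let $X$ and $H_i$, $1\leq i\leq n$, be the vector fields of parallel transport along $e_0$ and $e_i$. Let $B_i$ rotate $e_0$ towards $e_i$, and let $R_{ik}$, $1\leq i<k\leq n$, rotate $e_i$ towards $e_k$. Set $U_i=H_i+B_i$ and $S_i=H_i-B_i$. The fields $U_i,S_i,X,R_{ik}$ are a basis of the Lie algebra, so they preserve $m$ and their brackets have constant coefficients. The flow $\vf_r$ of $X$ commutes with the $R_{ik}$, and
\begin{equation}\label{eq:anosov}
U_i(G\circ\vf_r)=e^{r}(U_iG)\circ\vf_r,\qquad S_i(G\circ\vf_r)=e^{-r}(S_iG)\circ\vf_r .
\end{equation}
The $U_i$ commute with each other. For $\xi\in\bR^n$ let $\hor_\xi$ be the time-one map of $\sum\xi_iU_i$. In the above basis, its differential is a polynomial of degree two in $\xi$.

\begin{thm}[\cite{Mo}, {\cite[Section 2.4]{KM}}]\label{thm:mixing}
Fix $\psi\in\cC^\infty_c(\bR^n)$ with $\int\psi=1$. There is $c_0\in(0,1)$ such that, for all $G,G'\in\cC^1(\bF)$ with $\av G=0$, and all $r\geq0$, $\lambda\geq1$, $x\in\bF$,
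\begin{align}
|\av{G'\cdot G\circ\vf_r}|&\leq\Const e^{-c_0r}\|G\|_{\cC^1}\|G'\|_{\cC^1},\label{eq:mixing}\\
\Big|\int\psi(\xi)\,G(\hor_{\lambda\xi}x)\,d\xi\Big|&\leq\Const\lambda^{-c_0}\|G\|_{\cC^1}.\label{eq:horo}
\end{align}
\end{thm}
These are exponential mixing and effective equidistribution of horospheres.\footnote{ The references use smoother functions. The $\cC^1$ form follows by mollification, with a smaller $c_0$. For \eqref{eq:horo}, note that $\hor_{\lambda\xi}=\vf_r\circ\hor_\xi\circ\vf_{-r}$ when $\lambda=e^r$.}
Since $V,V_t,V_{tt}$ have zero mean, the following functions of $t$ are bounded and have bounded derivative:
\[
D(t)=\int_0^\infty\av{V_t\cdot V_t\circ\vf_r}\,dr,\qquad I(t)=\int_0^\infty\av{V\cdot V_t\circ\vf_r}\,dr .
\]
All the factors are evaluated at the same time $t$. We also set
\[
\bar D(t)=\frac1\tau\int_0^\tau D(t+u)\,du,\qquad D_1(t)=-\frac1\tau\int_0^\tau(\tau-u)D(t+u)\,du .
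\]
Then
\begin{equation}\label{eq:derivatives}
I'=D+\int_0^\infty\av{V\cdot V_{tt}\circ\vf_r}\,dr,\qquad D_1'=D-\bar D .
\end{equation}
From now on $\cA$ is given by \eqref{eq:generator} with $\bar D=\bar D(t)$. For periodic $V$, taking $\tau$ to be the period makes $\bar D$ constant.

\begin{lem}\label{lem:positive}
We have $\const\leq\bar D(t)\leq\Const$ for all $t$.
\end{lem}
\begin{proof}
Let $f\in\cC^\infty(M)$ have zero mean. Then $\int_0^\infty\av{f\cdot f\circ\vf_r}dr$ is half the asymptotic variance of $f$, hence non-negative. If it vanishes, $f$ is the derivative of a continuous function along the geodesic flow \cite{Ra,Li}, so its integral over every closed geodesic is zero. In negative curvature this forces $f=0$ \cite{GK,CS}.

By \eqref{eq:mixing} the variance is continuous in the $\cC^1$ topology. The functions $V_t(\cdot,t)$ lie in a $\cC^1$-compact set of smooth functions. Hence $D(t)\geq\const$ whenever $\sup_M|\nabla V_t(\cdot,t)|\geq\eta/2$. By \ref{a:force} and the bound on $\nabla V_{tt}$, this holds on a subinterval of fixed length of each interval of length $\tau$.
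\end{proof}

\section{The fast-slow system and its standard measures}\label{sec:standard}
\subsection{The equations}
At high energy write $\dot q=v\,e_0$, and set
\[
y=\tfrac12\log 2E,\qquad\ve=e^{-y},\qquad\sigma=(1-2\ve^2V)^{-1/2},
\]
so that $1/v=\ve\sigma$. Note that $\ve$ is a function of $y$. We use the arclength $s$ as time. By \eqref{eq:newton}, $\nabla_se_0$ is the component of $-v^{-2}\nabla V$ orthogonal to $e_0$, while $dt/ds=1/v$ and $dE/ds=V_t/v$. Hence the motion is the projection of the flow of
\begin{equation}\label{eq:Z}
Z=X+\ve^2\sigma^2\,Y+\ve\sigma\,\partial_t+\ve^3\sigma V_t\,\partial_y,\qquad Y=-\sum_i(H_iV)B_i,
\end{equation}
in the variables $z=(x,t,y)$. Since $B_iH_iV=-XV$, the divergence of $Y$ with respect to $m$ is
\begin{equation}\label{eq:divY}
\Div Y=(d-1)XV .
\end{equation}

We know nothing about the motion at low energy, so we replace it by a steady drift. Let $\chi$ be a smooth non-decreasing function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $L$ be a large integer; the constants $\Const,\const$ will not depend on it. On $\bF\times\bR^2$ define
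\[
Z^\pm=X+\chi(y-L)(Z-X)\pm\kappa(y)\,\partial_y ,
\]
where $\kappa(y)=(1+2\|V_t\|_\infty)\,e^{-3L}\,(1-\chi(y-L-10))$. These fields are complete, and
\begin{equation}\label{eq:layers}
\begin{aligned}
&Z^\pm=Z&&\text{for }y\geq L+11,\\
&Z^\pm=Z\pm\kappa\,\partial_y,\quad|Z^\pm y|\leq\Const\ve^3&&\text{for }y\geq L+1,\\
&\pm Z^\pm y\geq e^{-3L}&&\text{for }y\leq L+10 .
\end{aligned}
\end{equation}
Until the end of Section \ref{sec:versus} the sign is arbitrary.

Let $\{W_\nu\}$ be the list of the fields $S_i,X,R_{ik},\partial_t,\partial_y$. Together with the $U_i$ they form a frame on $\bF\times\bR^2$. Write
\[
Z^\pm=Z_0+P,\qquad Z_0=X+\chi(y-L)\,\ve\,\partial_t,\qquad P=\sum_ip_iU_i+\sum_\nu\hat p_\nu W_\nu .
\]
By \eqref{eq:Z}, the coefficients $p_i,\hat p_\nu$, and each of their derivatives along the frame, are $\cO(\delta)$, where $\delta=\delta(y)=e^{-2\max\{y,L\}}$.

\subsection{Standard measures}
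Fix $x_0\in\bF$, $t_0\in\bR$ and $y_0\geq L+11$. Let $\xi\in\bR^n$ be random, with density $\rho$ proportional to $e^{-\sqrt{1+|\xi|^2}}$, and write $\bP,\bE$ for probability and expectation. Let $z_s=(x_s,t_s,y_s)$ be the orbit of $Z^\pm$ starting from $(\hor_\xi x_0,t_0,y_0)$, and set
\[
\mu_s(G)=\bE\,G(z_s).
\]
This is a standard pair without boundary, so we will never have to cut it. All the estimates below are uniform in $x_0$ and $t_0$.

\begin{rem}\label{rem:null}
If $x_0$ is distributed according to $m$, so is $\hor_\xi x_0$. Hence a bound on $\bP$ that is uniform in $x_0$ is a bound on the Liouville measure of initial directions with the given $t_0,y_0$.

An orbit that stays in $\{y\geq L+11\}$ is an orbit of \eqref{eq:newton}. Along it $s\to\infty$ if and only if $t\to\infty$, because $v\geq1$ and $v$ grows at most linearly in $t$. The evolution of \eqref{eq:newton} between two times preserves null sets, so Fubini's theorem gives the following principle. Suppose that a property of the forward orbit holds $\bP$-almost surely for all $x_0,t_0,y_0$. Then almost every orbit of \eqref{eq:newton} has this property starting from any integer time after which it stays in $\{y\geq L+11\}$.
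\end{rem}

Let $a$ and $b$ be the $U$ and $W$ components of the matrix $\partial z_s/\partial\xi$. As long as $a$ is invertible, set $\beta=ba^{-1}$ and define vector fields on $\bR^n$ by $T_i=\sum_k(a^{-1})_{ki}\,\partial_{\xi_k}$. Then
\begin{equation}\label{eq:tangent}
T_i(G\circ z_s)=\Big(U_iG+\sum_\nu\beta_{\nu i}W_\nu G\Big)(z_s).
\end{equation}
Finally, let $\alpha_i=\rho^{-1}\Div(\rho\,T_i)$ and $\delta_s=\delta(y_s)$.

\begin{lem}\label{lem:geometry}
If $L$ is large, then $a$ is invertible for all $s\geq0$ and all $\xi$, with $\|a^{-1}\|\leq1$. Moreover,
\[
|\beta|+\max_i|T_i\beta|\leq\Const\delta_s,\qquad|\alpha|\leq e^{-s/2}+\Const\delta_s .
\]
\end{lem}
\begin{proof}
A dot denotes $d/ds$ and norms are Euclidean. The components of a tangent vector carried by the flow solve a linear equation whose matrix $\Omega(z_s)$ is that of $-\operatorname{ad}Z^\pm$ in our frame. By \eqref{eq:anosov} its blocks are
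\[
\Omega_{uu}=\mathrm{Id}+\cO(\delta),\qquad\Omega_{uw},\ \Omega_{wu}=\cO(\delta),\qquad\Omega_{ww}=\Lambda+\cO(\delta^{1/2}).
\]
Here $\Lambda$ is a constant diagonal matrix with entries $0$ and $-1$. The remainders obey the same bounds after differentiation along the frame.

For large $L$ we have $|\dot\delta_s|\leq\delta_s/4$. Hence, for $f\geq0$,
\begin{equation}\label{eq:compare}
\dot f\leq-\tfrac34f+C\delta_s\quad\Longrightarrow\quad f_s\leq f_0e^{-s/2}+2C\delta_s .
\end{equation}
Setting $J=\Omega_{uu}+\Omega_{uw}\beta$, we find
\[
\dot a=Ja,\qquad\dot\beta=\Omega_{wu}+\Omega_{ww}\beta-\beta J,\qquad\dot T_i=-\sum_kJ_{ki}T_k .
\]
At $s=0$ we have $a=\mathrm{Id}$, $\beta=0$ and $|\alpha|=|\nabla\log\rho|\leq1$. While $|\beta|\leq1$, \eqref{eq:compare} applies to $|\beta|$ and gives $|\beta|\leq\Const\delta_s<1$. So this bound holds for all $s$, and $J=\mathrm{Id}+\cO(\delta_s)$. This also proves the claims on $a$.

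Next, $(T_i\beta)^{\textstyle\cdot}=T_i\dot\beta-\sum_kJ_{ki}T_k\beta$. By \eqref{eq:tangent}, the terms in which $T_i$ falls on $\Omega$ are $\cO(\delta_s)$. Writing $T\beta$ for the collection of the $T_k\beta$, we obtain
\[
(T_i\beta)^{\textstyle\cdot}=(\Lambda-2)T_i\beta+\cO(\delta_s^{1/2}|T\beta|)+\cO(\delta_s).
\]
By \eqref{eq:compare}, $|T\beta|\leq\Const\delta_s$, and therefore $T_kJ=\cO(\delta_s)$. Finally,
\[
\dot\alpha_i=-\sum_kJ_{ki}\alpha_k-\sum_kT_kJ_{ki},
\]
and \eqref{eq:compare} applies once more.
\end{proof}

\subsection{Equidistribution at a given energy}
Fix an integer $j\geq L+4$ and set
\[
\ve_j=e^{-j},\qquad\pi_s=\bP(|y_s-j|\leq1),\qquad\Pi_s=\bP(|y_s-j|\leq2).
\]
By \eqref{eq:layers}, an orbit that meets $\{|y-j|\leq2\}$ changes its $y$ by less than $1$ within a time $e^j$, forwards or backwards. In particular,
\begin{equation}\label{eq:mass}
\pi_{s'}\leq\Pi_s\qquad\text{if }|s-s'|\leq e^j .
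\end{equation}

In this subsection $G$ is a smooth function on $\bF\times\bR^2$, with bounded derivatives, that vanishes outside $\{|y-j|\leq1\}$. Its average $\av G$ over $x$ is a function of $(t,y)$. We use two norms,
\[
\|G\|_w=\|G\|_\infty+\max_\nu\|W_\nu G\|_\infty,\qquad\|G\|_1=\|G\|_w+\max_i\|U_iG\|_\infty .
\]
The composition of $G$ with the flow of $Z_0$ is
\[
G_r(x,t,y)=G(\vf_rx,\,t+\ve r,\,y).
\]
We have $\partial_yG_r=(\partial_yG)_r-\ve r(\partial_tG)_r$. Together with \eqref{eq:anosov} this gives
\begin{equation}\label{eq:norms}
\|G_r\|_w\leq\Const\|G\|_w,\qquad\|G_r\|_1\leq\Const e^r\|G\|_1\qquad(0\leq r\leq e^j).
\end{equation}
Since $\frac d{dr}\mu_{s-r}(G_r)=-\mu_{s-r}(PG_r)$, for $0\leq T\leq s$ we have
\begin{equation}\label{eq:duhamel}
\mu_s(G)=\mu_{s-T}(G_T)+\int_0^T\mu_{s-r}(PG_r)\,dr .
\end{equation}
The function $PG_r$ is exponentially large in $r$. To deal with it we write
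\[
PG=QG+\sum_iU_i(p_iG),\qquad QG=-\sum_i(U_ip_i)G+\sum_\nu\hat p_\nu W_\nu G .
\]
The operator $Q$ contains no unstable derivative of $G$, and $\av{QG}=\av{PG}$.

\begin{lem}\label{lem:parts}
For $s\geq4j$ we have $|\mu_s(U_iG)|\leq\Const\ve_j^2\|G\|_w\pi_s$. Consequently,
\[
|\mu_s(PG)-\mu_s(QG)|\leq\Const\ve_j^4\|G\|_w\pi_s,\qquad|\mu_s(PG)|\leq\Const\ve_j^2\|G\|_w\pi_s .
\]
\end{lem}
\begin{proof}
The fields $T_i$ are bounded and $\rho$ decays exponentially, so we can integrate by parts in $\xi$. By \eqref{eq:tangent},
\[
\mu_s(U_iG)=-\bE\big[\alpha_iG(z_s)\big]-\sum_\nu\bE\big[\beta_{\nu i}W_\nu G(z_s)\big].
\]
Now use Lemma \ref{lem:geometry} and $e^{-s/2}\leq\ve_j^2$. For the other two bounds, apply the first to $p_iG$ and note that $\|QG\|_\infty\leq\Const\ve_j^2\|G\|_w$.
\end{proof}

\begin{lem}\label{lem:equi}
Let $c_1=c_0/4$ and $0\leq r\leq e^j$.
\begin{enumerate}
\item\label{i:free} If $\av G=0$ and $s\geq4j$, then $|\mu_s(G_r)|\leq\Const e^{-c_1r}\|G\|_1\pi_s$.
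\item\label{i:true} If $s\geq4j+r$, then
\[
|\mu_s(G-\av G)|\leq\Const\big(e^{-c_1r}\|G\|_1+\ve_j^2\,r\,\|G\|_w\big)\sup_{s'\in[s-r,s]}\pi_{s'} .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\lambda=e^{r/4}$ and $G^\lambda=\int\psi(\xi)\,G\circ\hor_{\lambda\xi}\,d\xi$, where $\hor$ acts on $x$ only. If $\av G=0$, then \eqref{eq:horo} gives $\|G^\lambda\|_\infty\leq\Const e^{-c_1r}\|G\|_1$. The $U_i$ commute with $\hor$, so
\[
G-G^\lambda=\sum_iU_iK_i,\qquad K_i=-\int\psi(\xi)\,\xi_i\int_0^\lambda G\circ\hor_{u\xi}\,du\,d\xi .
\]
The differential of $\hor_{u\xi}$ is quadratic in $u$, whence $\|K_i\|_1\leq\Const\lambda^3\|G\|_1$. By \eqref{eq:anosov},
\[
(G-G^\lambda)_r=e^{-r}\sum_iU_i\big((K_i)_r\big).
\]
All these functions vanish outside $\{|y-j|\leq1\}$. By Lemma \ref{lem:parts} and \eqref{eq:norms}, the $\mu_s$ integral of the last one is $\cO(e^{-r/4}\|G\|_1\pi_s)$. This proves \ref{i:free}.

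For \ref{i:true}, apply \eqref{eq:duhamel} to $G-\av G$ with $T=r$. Bound the first term by \ref{i:free}, and the integrand by Lemma \ref{lem:parts} and \eqref{eq:norms}.
\end{proof}

\section{Hamiltonian versus diffusive}\label{sec:versus}
We now compute the mean velocity of $y$. Its pointwise size is $\ve^3$, and we need it up to an error much smaller than $\ve^6$. For a function $g(y)$ define the corrector
\[
\Psi_g(t,y)=\frac{d-2}2\,\ve^4g\,\av{V^2}-\ve^5g\,I-\ve^5\big(g'+(d-5)g\big)D_1 .
\]
Its first term corresponds to the classical adiabatic invariant $\int_M(E-V)^{d/2}dq$. Set
\[
T=4j/c_1,\qquad T'=(T+2j)/c_1,\qquad T_*=4j+T+T' .
\]
These times are $\cO(j)$, and we take $L$ so large that $T_*\leq e^j$ for all $j\geq L+4$.

\begin{lem}\label{lem:response}
Let $g$ be smooth and supported in $[j-1,j+1]$. For all $s\geq T_*$,
\[
\mu_s\big(g\,Z^\pm y+Z^\pm\Psi_g\big)=\mu_s\Big(\bar D\,\ve^6\big(g'+(d-5)g\big)\pm\kappa g\Big)+\cO\big(j^2\ve_j^7\,\|g\|_{\cC^2}\Pi_s\big).
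\]
\end{lem}
\begin{proof}
We may assume $\|g\|_{\cC^2}=1$. All the times that occur belong to $[s-T-T',s]$. They are at least $4j$, and \eqref{eq:mass} applies to them. Since $\sigma=1+\ve^2V+\cO(\ve^4)$,
\[
g\,Z^\pm y=A+\ve^5gVV_t\pm\kappa g+\cO(\ve^7|g|),\qquad A=\ve^3gV_t .
\]
By Lemma \ref{lem:equi}\ref{i:true} with $r=T'$,
\begin{equation}\label{eq:easy}
\mu_s(\ve^5gVV_t)=\mu_s\big(\ve^5g\av{VV_t}\big)+\cO(j\ve_j^7\Pi_s).
\end{equation}
It remains to compute $\mu_s(A)$.

\smallskip\noindent\emph{Step 1: reduction to averages over $x$.}
We apply \eqref{eq:duhamel} to $A$. Since $\av A=0$, Lemma \ref{lem:equi}\ref{i:free} gives $\mu_{s-T}(A_T)=\cO(\ve_j^7\Pi_s)$. Let $0\leq r\leq T$. We have $\|A_r\|_w\leq\Const\ve_j^3$, so Lemma \ref{lem:parts} gives
\[
\mu_{s-r}(PA_r)=\mu_{s-r}(QA_r)+\cO(\ve_j^7\Pi_s).
\]
Each $W_\nu A_r$ is a combination of the functions $(W_{\nu'}A)_r$. The coefficients depend only on $r$ and $y$, and are bounded together with their $y$ derivative. Thus \eqref{eq:norms} yields
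\[
\|QA_r\|_w\leq\Const\ve_j^5,\qquad\|QA_r\|_1\leq\Const e^T\ve_j^5 .
\]
We have $e^{-c_1T'}e^T=\ve_j^2$. Hence Lemma \ref{lem:equi}\ref{i:true}, used with the time $T'$, gives
\[
\mu_{s-r}(PA_r)=\mu_{s-r}(q_r)+\cO(j\ve_j^7\Pi_s),\qquad q_r(t,y):=\av{QA_r}=\av{PA_r}.
\]
The first derivatives of $q_r$ are $\cO(\ve_j^5)$. If $|y_s-j|\leq2$, then
\[
(t_{s-r},y_{s-r})=(t_s-re^{-y_s},\,y_s)+\cO(j\ve_j^3).
\]
Otherwise $q_r$ vanishes at both points. We conclude that
\begin{equation}\label{eq:step1}
\mu_s(A)=\mu_s(\Theta)+\cO(j^2\ve_j^7\Pi_s),\qquad\Theta(t,y)=\int_0^Tq_r(t-\ve r,y)\,dr .
\end{equation}

\smallskip\noindent\emph{Step 2: computation of $\Theta$.}
For $|y-j|\leq1$ we have
\[
P=\ve^2Y+\ve^3(V\partial_t+V_t\partial_y)\pm\kappa\,\partial_y+P',
\]
where the coefficients of $P'$ and their derivatives are $\cO(\ve^4)$. Integrating the $U_i$ by parts in $x$, we get $\av{P'A_r}=\cO(\ve^7)$. The term $\kappa\av{\partial_yA_r}$ vanishes because $\av{A_r}=0$.

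We evaluate the other terms at $(t-\ve r,y)$, where $A_r=\ve^3g\,V_t(\vf_rx,t)$. Write $V^r=V(\cdot,t-\ve r)$ and $V_t^r=V_t(\cdot,t-\ve r)$. Functions without the superscript are taken at time $t$. By \eqref{eq:divY},
\[
\av{\ve^2YA_r}=-(d-1)\ve^5g\,\av{XV^r\cdot V_t\circ\vf_r}=(d-1)\ve^5g\,\av{V^r\cdot\partial_r(V_t\circ\vf_r)} .
\]
We integrate by parts in $r$, using $\partial_rV^r=-\ve V_t^r$. By \eqref{eq:mixing}, the boundary term at $T$ is negligible, and replacing $V_t^r$ by $V_t$ in a correlation costs $\cO(\ve re^{-c_0r})$. Therefore
\[
\int_0^T\av{\ve^2YA_r}\,dr=(d-1)\,g\,\big(-\ve^5\av{VV_t}+\ve^6D\big)+\cO(\ve^7).
\]
Next, at the same point,
\[
\partial_tA_r=\ve^3g\,V_{tt}\circ\vf_r,\qquad\partial_yA_r=\ve^3(g'-3g)\,V_t\circ\vf_r-\ve^4r\,g\,V_{tt}\circ\vf_r .
\]
By \eqref{eq:mixing} and \eqref{eq:derivatives},
\[
\int_0^T\ve^3\av{V^r\partial_tA_r+V^r_t\partial_yA_r}\,dr=\ve^6g\,(I'-D)+\ve^6(g'-3g)D+\cO(\ve^7).
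\]
Adding the contributions, we obtain
\begin{equation}\label{eq:step2}
\Theta=-(d-1)\ve^5g\av{VV_t}+\ve^6gI'+\ve^6\big(g'+(d-5)g\big)D+\cO(j\ve^7).
\end{equation}
The remainder vanishes outside $\{|y-j|\leq1\}$.

\smallskip\noindent\emph{Step 3: the corrector.}
The first derivatives of $\Psi_g$ are $\cO(\ve^4)$, so $Z^\pm\Psi_g=\ve\,\partial_t\Psi_g+\cO(\ve^7)$. By \eqref{eq:derivatives},
\[
\ve\,\partial_t\Psi_g=(d-2)\ve^5g\av{VV_t}-\ve^6gI'-\ve^6\big(g'+(d-5)g\big)(D-\bar D).
\]
When we add this to \eqref{eq:easy}, \eqref{eq:step1} and \eqref{eq:step2}, the terms containing $\av{VV_t}$, $I'$ and $D$ cancel. The Lemma follows.
\end{proof}

We can now sum over the energy scales. For a smooth function $F(y)$ let
\[
\cM_F(y)=\max_{1\leq k\leq3}\ \sup_{|y'-y|\leq3}|F^{(k)}(y')| .
\]

\begin{prop}\label{prop:dynkin}
Let $L$ be large, let $F$ be smooth and constant on $(-\infty,L+4]$, and set $\tilde F=F+\Psi_{F'}$. Then $|\tilde F-F|\leq\Const\ve^4\cM_F$ and, for all $S\geq0$,
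\begin{multline*}
\Big|\mu_S(\tilde F)-\mu_0(\tilde F)-\int_0^S\mu_s\big(\cA F\pm\kappa F'\big)\,ds\Big|\\
\leq\Const\cM_F(y_0)+\Const\int_0^S\mu_s\big(y^2\ve^7\cM_F\big)\,ds .
\end{multline*}
\end{prop}
\begin{proof}
The first bound is immediate. Write $F'=\sum_{j\geq L+4}g_j$, where
\[
g_j(y)=F'(y)\big(\chi(y-j+1)-\chi(y-j)\big).
\]
Then $g_j$ is supported in $[j-1,j+1]$, and $\|g_j\|_{\cC^2}\leq\Const\cM_F(y)$ whenever $|y-j|\leq2$. The corrector is linear in $g$, so
\[
\frac d{ds}\mu_s(\tilde F)=\sum_j\mu_s\big(g_jZ^\pm y+Z^\pm\Psi_{g_j}\big).
\]
Only finitely many terms are non-zero for $s\leq S$.

For $s\geq T_*=T_*(j)$ we apply Lemma \ref{lem:response} to the $j$-th term. The errors add up to at most $\Const\mu_s(y^2\ve^7\cM_F)$.

For $s<T_*(j)$, both integrals in Lemma \ref{lem:response} are $\cO(\ve_j^3\|g_j\|_{\cC^2})$, and they vanish unless $|y_0-j|\leq2$. This concerns at most five values of $j$, each for a time $\cO(j)$. Their total contribution is $\cO(\cM_F(y_0))$.
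\end{proof}

Thus a Lyapunov function of the diffusion is also one, in the mean, for the Hamiltonian system. We will combine this with an elementary fact. Since $|\dot y_s|\leq1$,
\begin{equation}\label{eq:occupation}
\int_0^\infty w(y_s)\,ds<\infty\ \text{ and }\ \inf_sy_s\geq L\quad\Longrightarrow\quad y_s\to\infty,
\end{equation}
for every continuous function $w>0$ on $[L,\infty)$.

\section{High dimension: escape}\label{sec:escape}
\begin{thm}\label{thm:escape}
Assume \ref{a:hyp}, \ref{a:force} and $d\geq6$.
\begin{enumerate}
\item\label{i:most} For each $a\in(0,\frac{d-5}2)$ there is $C_a$ with the following property. For all $t_0\in\bR$ and $E_0\geq C_a$, the set of $u\in SM$ such that the orbit starting at time $t_0$ in direction $u$ with energy $E_0$ is not escaping has
\[
\Liou\text{-measure at most }C_aE_0^{-a}.
\]
In particular, the escaping orbits have infinite volume.
\item\label{i:dicho} There is $E_*$ such that almost every orbit is escaping or satisfies $\liminf_{t\to\infty}E(t)\leq E_*$.
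\item\label{i:rate} For almost every escaping orbit and every $\zeta>0$, we have $E(t)\leq t^{2/5+\zeta}$ for all large $t$. Moreover, $E(t)\geq t^{2/5-\zeta}$ outside a set of times of density zero.
\end{enumerate}
\end{thm}
\begin{proof}
We use $Z^+$. By \eqref{eq:layers}, $y_s\geq L+10$ for all $s$. So it suffices to specify $F$ on $[L+5,\infty)$ and extend it in any way allowed by Proposition \ref{prop:dynkin}.

Let $0<\gamma<d-5$ and $F=e^{-\gamma y}$. On $\{y\geq L+10\}$ we have
\[
\cA F=-\gamma(d-5-\gamma)\bar D\,\ve^6F,\qquad\kappa F'\leq0,\qquad\cM_F\leq\Const F .
\]
Choose $L$ large, depending on $\gamma$. Then $0\leq\tilde F\leq2F$ and, by Lemma \ref{lem:positive}, the error $\Const y^2\ve^7\cM_F$ is at most $\frac12|\cA F|$. Proposition \ref{prop:dynkin} and monotone convergence give
\begin{equation}\label{eq:green}
\bE\int_0^\infty e^{-(6+\gamma)y_s}\,ds\leq C_\gamma e^{-\gamma y_0}.
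\end{equation}
By \eqref{eq:occupation}, $y_s\to\infty$ almost surely. With Remark \ref{rem:null} this proves \ref{i:dicho}, for $E_*=\frac12e^{2(L+11)}$ and, say, $\gamma=\frac12$.

Suppose $y_0\geq L+12$. An orbit that reaches $L+11$ spends at least one unit of time below $L+12$. By \eqref{eq:green} and Markov's inequality,
\[
\bP\big(\inf_sy_s\leq L+11\big)\leq C_\gamma e^{(6+\gamma)(L+12)}\,(2E_0)^{-\gamma/2}.
\]
Outside this event the orbit solves \eqref{eq:newton}, and it is almost surely escaping. Taking $\gamma=2a$ and using Remark \ref{rem:null}, we obtain \ref{i:most}.

We turn to \ref{i:rate}. An escaping orbit eventually stays above any given level, so we are free to let $L$ depend on $\zeta$. It suffices to consider countably many $\zeta$. Along such an orbit $ds=v\,dt$, $ve^{-y}\to1$ and $2E/v^2\to1$.

By \eqref{eq:green} and Remark \ref{rem:null}, almost every escaping orbit satisfies $\int^\infty v^{-5-\gamma}dt<\infty$. Hence the set of large $t$ for which $v^{5+\gamma}\leq t$ has finite measure with respect to $dt/t$, and so it has density zero. Choosing $\gamma$ small gives the lower bound.

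For the upper bound, fix a small $\zeta'>0$, let $k>\max\{6,1/\zeta'\}$ and take $F=e^{ky}$. If $L$ is large, depending on $k$, then $\tilde F\geq F/2$ on $\{y\geq L+10\}$. On the same set, both integrands in Proposition \ref{prop:dynkin} are bounded by a constant times $e^{(k-6)y}$. By Jensen's inequality, $f(S)=\bE\,e^{ky_S}$ satisfies
\[
f(S)\leq C+C\int_0^Sf(s)^{1-6/k}\,ds ,
\]
where $C$ may depend on $k$, $L$ and $y_0$. Hence $f(S)\leq C'(1+S)^{k/6}$. For integer $N\geq1$ it follows that
\[
\bP\big(e^{y_N}>N^{1/6+\zeta'}\big)\leq C''N^{-k\zeta'},
\]
which is summable. We apply the Borel--Cantelli lemma, the bound $|\dot y_s|\leq1$ and Remark \ref{rem:null}. For almost every escaping orbit, $v$ is eventually at most a constant times $s^{1/6+\zeta'}$. Then $t=\int ds/v$ is eventually at least a positive constant times $s^{5/6-\zeta'}$. So $v$ is at most a constant times $t^{(1+6\zeta')/(5-6\zeta')}$, and the upper bound follows by choosing $\zeta'$ small.
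\end{proof}

\section{Low dimension: recurrence}\label{sec:return}
\begin{thm}\label{thm:return}
Assume \ref{a:hyp}, \ref{a:force} and $2\leq d\leq5$. There is $E_*$ such that almost every orbit of \eqref{eq:newton} satisfies $\liminf_{t\to\infty}E(t)\leq E_*$. In particular, the escaping orbits have zero volume.
\end{thm}
\begin{proof}
We use $Z^-$. Let $F\geq0$ be smooth, constant on $(-\infty,L+4]$ and equal to $\sqrt y$ on $[L+5,\infty)$. On $\{y\geq L+10\}$ we have $\cM_F\leq\Const y^{-1/2}$ and $-\kappa F'\leq0$. Since $d\leq5$, we also have $\cA F\leq-\frac14\bar D\ve^6y^{-3/2}$ there. Hence, for large $L$,
\[
\cA F-\kappa F'+\Const y^2\ve^7\cM_F\leq-\const\,\ve^6y^{-3/2}\qquad(y\geq L+10).
\]
The left-hand side vanishes for $y<L+1$ and is bounded for $L+1\leq y\leq L+10$. By \eqref{eq:layers}, every orbit spends a total time at most $9e^{3L}$ in this last region. The difference $\tilde F-F$ is bounded. Thus Proposition \ref{prop:dynkin} gives
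\[
\sup_{S\geq0}\Big(\bE F(y_S)+\const\,\bE\int_0^Se^{-6y_s}y_s^{-3/2}\,\mathbf 1_{\{y_s\geq L+10\}}\,ds\Big)<\infty .
\]
Consider the event that $y_s\geq L+11$ for all $s$. On it, the bound on the second term and \eqref{eq:occupation} give $y_s\to\infty$ almost surely. On the other hand, the bound on the first term and Fatou's lemma give $\liminf_sF(y_s)<\infty$ almost surely. So the event has probability zero. Remark \ref{rem:null} concludes the proof, with $E_*=\frac12e^{2(L+11)}$.
\end{proof}

\begin{rem}
Let $V$ be periodic and $d\leq5$. The energy changes by a bounded amount during one period. So almost every orbit of the period map visits a fixed set of finite volume infinitely often. By Maharam's recurrence theorem \cite[Section 1.1]{Aa}, this map is conservative. Hence almost every orbit of high energy oscillates forever between the level $E_*$ and its initial level, up to arbitrarily small errors.
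\end{rem}

We end with two problems. We do not know whether, for $d\leq5$, almost every orbit has unbounded energy, since this depends on the dynamics below $E_*$. We also expect both theorems to hold for every Anosov geodesic flow. The obstacle is that Lemmata \ref{lem:geometry} and \ref{lem:response} differentiate the unstable bundle, which in general is only H\"older continuous.

\end{document}
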